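\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Scal}{Scal}

\begin{document}
\title[The Calder\'on problem with $L^{n/2}$ potentials]{On the anisotropic Calder\'on problem with $L^{n/2}$ potentials on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

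\begin{abstract}
We prove that on any smooth compact connected Riemannian manifold with boundary, of dimension $n\geq3$, a complex potential in $L^{n/2}$ is determined by the Cauchy data of the Schr\"odinger equation on an arbitrary open subset of the boundary. No limiting Carleman weight and no assumption on geodesics are needed. The main tool is a weighted $L^{2n/(n+2)}-L^{2n/(n-2)}$ estimate for a pair of Schr\"odinger equations near the diagonal of a product manifold. It takes the place of the uniform resolvent and Carleman estimates used to construct complex geometrical optics solutions.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this article is to solve the Calder\'on problem for potentials of critical integrability on an arbitrary compact Riemannian manifold. This problem motivated the $L^p$ resolvent estimates of Dos Santos Ferreira, Kenig and Salo \cite{DKS2}, which extend those of Kenig, Ruiz and Sogge \cite{KRS}. Such estimates yield $L^p$ Carleman estimates with limiting weights, and hence special solutions of the Schr\"odinger equation with unbounded potentials. However, limiting Carleman weights only exist on manifolds which are locally conformal to products \cite{DKSU}.

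Let $(M,g)$ be a smooth compact connected Riemannian manifold with smooth boundary, and let $\Gamma\subset\partial M$ be open and nonempty. For a complex potential $q\in L^{n/2}(M)$, the local Cauchy data set is
$$ C_q^\Gamma=\big\{(u|_{\partial M},\partial_\nu u|_\Gamma): u\in H^1(M),\ (\Delta_g-q)u=0,\ \supp u|_{\partial M}\subset\Gamma\big\}, $$
where the normal derivative is taken in the weak sense. When $0$ is not a Dirichlet eigenvalue, this is the graph of the local Dirichlet-to-Neumann map.

\begin{thm}\label{Main}
Let $n=\dim M\geq3$ and $q_1,q_2\in L^{n/2}(M)$. If $C_{q_1}^\Gamma=C_{q_2}^\Gamma$, then $q_1=q_2$.
\end{thm}

For Euclidean domains and full data, uniqueness is due to Sylvester and Uhlmann \cite{SU} for regular potentials, and to Chanillo \cite{Cha} and Lavine and Nachman \cite{Nac} in the critical class. Chung and Tzou \cite{CT} obtained a partial data result in that class. On manifolds, $L^{n/2}$ potentials were determined from full data in \cite{DKS1}, assuming that $M$ is conformally embedded in the product of a line and a simple manifold.

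The smooth problem has changed a great deal recently. Uhlmann and Wang \cite{UW} treated metrics close to the Euclidean one, and the determination of a smooth metric from one boundary patch was announced in \cite{OAI}. See \cite{CJLT,CLLT} for the problem with a potential and \cite{BLU} for the linearized problem. We use none of these results. To our knowledge, uniqueness in $L^{n/2}$ was only known in the presence of a limiting Carleman weight, and for arbitrary $\Gamma$ it is new even for Euclidean domains.

\begin{rem}
The exponent $n/2$ is the smallest one for which $\int quv$ is continuous on $H^1$ for every $q$ in the class. It is also the threshold for unique continuation \cite{JK,KT1}. The metric in Theorem \ref{Main} is smooth and known, and we prove neither stability nor reconstruction.
\end{rem}

Let us describe the method. Put $L_j=\Delta_g-q_j$. A product $U=u_1(x)u_2(y)$ of solutions solves the overdetermined system
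\begin{equation}\label{System}
L_{1,x}U=0,\qquad L_{2,y}U=0 .
\end{equation}
We treat \eqref{System} like the Cauchy--Riemann system, and the diagonal like a totally real submanifold, in the spirit of H\"ormander \cite{Hor} and of H\"ormander and Wermer \cite{HW}. A test function $f(x)$ can be corrected into a solution on a thin tube around the diagonal. Solutions on thin tubes can in turn be approximated by solutions on a fixed tube, on which the boundary data give information.

There are two difficulties. First, the weighted estimate for \eqref{System} degenerates along the diagonal. The missing positivity comes from a conformal metric of negative curvature; compare the role of curvature in \cite{PS}. Secondly, an $L^2$ estimate cannot absorb an $L^{n/2}$ potential. We need an $L^p-L^{p'}$ bound for the minimal solution, uniformly in the width of the tube, although the system has an infinite-dimensional kernel. This bound is the heart of the paper.

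Several ideas are borrowed. The change of weight in Section \ref{Sec:Min} is inspired by \cite{DF,BC}. The embedding in Section \ref{Sec:Lp} is a variable coefficient relative of those in \cite{KRS,Hab}. In Section \ref{Sec:Loc} we use an inversion as in \cite{DKSjU} and quantitative Runge approximation as in \cite{RS}. That subsection is an analogue of the cross theorem for separately holomorphic functions, and we claim no priority for its qualitative content over the recent work on the smooth problem.

We write $p=2n/(n+2)$, $p'=2n/(n-2)$ and $\jp{t}=(1+t^2)^{1/2}$. The notation $A\lesssim B$ means $A\leq CB$ with $C$ depending only on fixed data, and $A\simeq B$ means $A\lesssim B\lesssim A$.

Section \ref{Sec:Cl} collects classical estimates. Section \ref{Sec:L2} proves weighted $L^2$ estimates for the system near the diagonal. Section \ref{Sec:Lp} upgrades them to $L^p$ estimates and constructs solutions. The last section deduces Theorem \ref{Main}.

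\section{Classical estimates}\label{Sec:Cl}

We start with the local $L^p$ Carleman estimate for a smooth metric \cite{DSF,KT2}.

\begin{thm}\label{Carleman}
Let $\phi$ be smooth and real near $x_0$, with $\phi(x_0)=0$ and $d\phi(x_0)\neq0$. Let $\phi_A=e^{A\phi}-1$ with $A$ large. There is a neighbourhood $B$ of $x_0$ such that
$$ \|e^{t\phi_A}u\|_{L^{p'}}\leq C\|e^{t\phi_A}\Delta_gu\|_{L^p} $$
for all $u\in C_0^\infty(B)$ and all large $t$.
\end{thm}

After shrinking $B$, one may replace $\Delta_g$ by $L_j$, and take any $u\in H^1$ compactly supported in $B$ with $L_ju\in L^p$. The usual covering argument then gives unique continuation in quantitative form. If $\Omega$ is open and connected, $B_0\subset\Omega$ is a ball and $S\subset\Omega$ is compact, there is $\alpha\in(0,1)$ such that
\begin{equation}\label{Small}
\|u\|_{L^2(S)}\lesssim\|u\|_{L^2(B_0)}^\alpha\|u\|_{L^2(\Omega)}^{1-\alpha}\quad\text{if }L_ju=0\text{ in }\Omega .
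\end{equation}

The second tool is the Stein--Tomas theorem \cite[Chapter IX]{Ste}. We fix
$$ \theta=\frac12+\frac1{4n},\qquad \frac1{p_*}=\frac12-\frac{2\theta}n,\qquad\text{so that } p'<p_*<\infty. $$

\begin{lemma}\label{ST}
Let $a,e\in\R^n$ with $|e|=1$, let $b,b'\in\R$ and $\Lambda,\tau>0$. Put $m(\xi)=\big||\xi-a|^2-b\big|+\tau|e\cdot\xi-b'|$. With a constant depending only on $n$,
$$ \|F\|_{L^{p_*}(\R^n)}\lesssim\Lambda^{\theta}(\Lambda/\tau^2)^{\theta/n}\,\|(1+m/\Lambda)\widehat F\|_{L^2}. $$
\end{lemma}

\begin{proof}
Since $\theta(1+1/n)<1$, a dyadic decomposition in $m$ reduces us to the case where $m\leq\Lambda$ on $\supp\widehat F$. Take $e=e_1$. For fixed $\xi_1$, the remaining frequencies lie in a set $\{||\xi'-a'|^2-c|\leq\Lambda\}\subset\R^{n-1}$.

The $L^2-L^{p_*}$ norm of the projection on this set is $O(\Lambda^{\theta(n-1)/n})$. If $c\leq2\Lambda$, this is Bernstein's inequality. Otherwise the Stein--Tomas theorem in $\R^{n-1}$ applies since $p_*\geq p'$. It gives the bound $\Lambda^{1/2}c^{\theta(n-1)/n-1/2}$, and the exponent of $c$ is negative. Finally $\xi_1$ lies in an interval of length $2\Lambda/\tau$. The inequalities of Hausdorff--Young and H\"older in $x_1$ therefore contribute $(\Lambda/\tau)^{2\theta/n}$.
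\end{proof}

For a bounded open set $B$, let $\cH_j(B)$ be the space of $u\in L^2(B)\cap H^1_{\rm loc}(B)$ with $L_ju=0$. It is closed in $L^2(B)$ by Caccioppoli's inequality. A \emph{joint solution} is an $H^1_{\rm loc}$ solution of \eqref{System}. Caccioppoli's inequality holds for joint solutions as well. The square integrable joint solutions on $B\times B$ form the Hilbert tensor product $\cH_1(B)\otimes\cH_2(B)$.

\begin{lemma}\label{Trace}
\emph{(i)} If $S\Subset B$ is open, the restriction $\cH_j(B)\to H^1(S)$ is Hilbert--Schmidt.

\emph{(ii)} A joint solution has a trace on the diagonal. Uniformly for small balls $B$ of radius $\ell$,
$$ \|U(y,y)\|_{L^{n/(n-2)}(B)}\lesssim\ell^{n-2}\Big(\ell^{-2n}\int_{2B\times2B}|U|^2\Big)^{1/2}. $$
\end{lemma}

\begin{proof}
The embedding $H^1_0\subset L^2$ on a bounded set belongs to a Schatten class. Composing sufficiently many such embeddings with Caccioppoli's inequality, on nested sets, proves (i).

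For (ii), rescale to $\ell=1$. The potentials are then small in $L^{n/2}$, so the bound in (i) is uniform. Expand $U$ in orthonormal bases $(u_k)$ of $\cH_1(2B)$ and $(v_k)$ of $\cH_2(2B)$. This gives
$$ |U(y,y)|\leq\|U\|_{L^2}\Big(\sum|u_k(y)|^2\Big)^{1/2}\Big(\sum|v_k(y)|^2\Big)^{1/2}. $$
The last two factors are bounded in $L^{p'}(B)$, by (i) and Sobolev's inequality.
\end{proof}

\section{$L^2$ estimates near the diagonal}\label{Sec:L2}

\subsection{The setting}

Put $\eps=1/(10n)$. In this section and the next, $(Z,h)$ is a complete simply connected manifold of dimension $n\geq3$ with a global orthonormal frame $(E_a)$. We are given a large number $R$ and a smooth function $\rho$ with $\inf\rho>0$, such that
\begin{gather}
\rho R\leq C_0,\qquad|\nabla^k\rho|\leq C_k\rho^{k+1},\qquad|\nabla^kE_a|\leq C_k\rho^k\quad(k\geq1),\tag{H1}\\
\Sec\leq-\rho^{2+2\eps},\tag{H2}\\
\|\rho f\|_{L^2}+\|f\|_{L^{p'}}\leq C_0\|\nabla f\|_{L^2},\qquad f\in C_0^\infty(Z).\tag{H3}
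\end{gather}
We are also given smooth complex functions $c_1,c_2$ on $Z$, with bounded derivatives, such that
\begin{equation}
|c_j|+|\nabla c_j|\leq\rho^{3/2}.\tag{H4}
\end{equation}
Implicit constants depend only on $n$ and the $C_k$. The symbol $o(1)$ refers to $R\to\infty$, with the same uniformity.

Let $r(x,y)$ be the distance, $\sigma=r^2/2$ and $N=\{r<R\}\subset Z\times Z$. The indices $1$ and $2$ refer to the variables $x$ and $y$. We identify $T_xZ$ and $T_yZ$ by the parallel transport $P$ along the geodesic, and set
$$ X=\nabla_1+\nabla_2,\qquad V=\tfrac12(\nabla_1-\nabla_2),\qquad\Delta_-=\tfrac12(\Delta_1-\Delta_2). $$
The components of $X$ are the vector fields $X_a=E_a+E_a'$, where $E_a'=PE_a$ acts on $y$. The first variation formula gives $X\sigma=0$ and $V\sigma=\nabla_1\sigma=-\nabla_2\sigma$.

By (H1), $\rho$ is comparable to a constant on each ball of radius $R$. When the metric is multiplied by $\rho^2$, such a ball has bounded radius and bounded geometry. As the curvature is negative, the exponential map, $\sigma$ and $P$ have bounded derivatives at that scale. Put $e_j=\Delta_j\sigma-n$. Taylor's formula at the diagonal gives, for $k\leq2$,
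\begin{equation}\label{Geom}
\begin{gathered}
|\nabla P|\lesssim\rho^2r,\qquad|\nabla_1\nabla_2\sigma|^2=n+O(\rho^2r^2),\qquad|\nabla^ke_j|\lesssim\rho^2r^{2-k},\\
|Xe_j|\lesssim\rho^3r^2,\qquad|\nabla^k(e_1-e_2)|\lesssim\rho^3r^{3-k}.
\end{gathered}
\end{equation}
The last two bounds hold because $X_a$ is tangent to the diagonal and $e_1-e_2$ is odd under the exchange of $x$ and $y$.

Let $\Div W=\frac12(\dv_1W-\dv_2PW)$, so that $-\Div$ is the transpose of $V$. From \eqref{Geom} and $\nabla X_a=\sum_bO(\rho)X_b+O(\rho^2r)$ we obtain
\begin{align}
\Div Xu&=\Delta_-u+O(\rho^2r)\nabla u,\label{DivX}\\
[\Delta_j,X_a]u&=O(\rho)\nabla Xu+O(\rho^2r)\nabla^2u+O(\rho^2)\nabla u.\label{Comm}
\end{align}
Here $\nabla Xu$ denotes the collection of the $\nabla(X_bu)$.

Our weights are
\begin{gather*}
\nu=(1-r^2/R^2)^{-1},\qquad\mu=\nu^4,\qquad\varphi=\tfrac1{14}R^2(\nu^7-1),\\
\tau=\mu^2\jp r,\qquad w=\rho(x)^{1+\eps}\mu^3\jp r^2 .
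\end{gather*}
Thus $d\varphi=\mu^2d\sigma$, and each derivative of $\mu$ with respect to $\sigma$ costs a factor $\nu/R^2$. Distinguishing the cases $\mu\jp r\geq\rho^{-3\eps}$ and $\mu\jp r\leq\rho^{-3\eps}$, one finds
\begin{equation}\label{Key}
\rho^{1-\eps}\tau=o(1)\jp w .
\end{equation}

Norms without index, scalar products and adjoints refer to $L^2=L^2(N,e^{-\varphi})$. We write $\|\Delta u\|^2=\|\Delta_1u\|^2+\|\Delta_2u\|^2$ and
\begin{align*}
\|u\|_*&=\|\Delta u\|+\|\mu Xu\|+\|wu\|,\\
\|u\|_{\cY}&=\|e^{-\varphi/2}u\|_{L^{p'}_xL^2_y}+\|e^{-\varphi/2}u\|_{L^{p'}_yL^2_x}.
\end{align*}
The dual of $\cY$ is $\cY'=e^{\varphi/2}(L^p_xL^2_y+L^p_yL^2_x)$. Unless otherwise stated, functions in this section belong to $C_0^\infty(N)$.

For any weight $b$ with $|\nabla\log b|\lesssim\tau$ we have
\begin{align}
\|b\nabla^2u\|+\|b\tau\nabla u\|&\lesssim\|b\tau^2u\|+\|b\Delta u\|,\label{Ell}\\
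\|b\nabla Xu\|&\lesssim\|b\tau Xu\|+\|b\Delta u\|+\|b\rho\tau u\|.\label{EllX}
\end{align}
The first is the interior elliptic estimate on balls of radius $c/\tau$. For the second, multiply $(\Delta_1+\Delta_2)X_au$ by $b^2X_a\bar u$ and integrate by parts. Move $X_a$ off the term $X_a(\Delta_1+\Delta_2)u$, and bound the commutator by \eqref{Comm} and \eqref{Ell}.

We also have
\begin{equation}\label{Hardy}
\|\mu\rho u\|+\|u\|_{\cY}\lesssim\|\mu Xu\|+o(1)\|wu\| .
\end{equation}
Indeed, let $f(x)$ be the $L^2_y$ norm of $\mu e^{-\varphi/2}u$. Since $X\sigma=0$ and $\dv_2E_a'=O(\rho^2r)$, the gradient of $f$ is bounded by the $L^2_y$ norm of $C\mu e^{-\varphi/2}(|Xu|+\rho^2r|u|)$. Apply (H3), and then exchange $x$ and $y$.

Finally, put $\mathcal L_j=\Delta_j-c_j$, where $c_1=c_1(x)$ and $c_2=c_2(y)$. These operators commute, so that
$$ DU=(\mathcal L_1U,\mathcal L_2U),\qquad D(u_1,u_2)=\mathcal L_1u_2-\mathcal L_2u_1 $$
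define a complex. Its three terms will be called forms of degree $0$, $1$ and $2$. For $1$-forms we set
$$ u_\pm=u_1\pm u_2,\qquad\cD u=(D^*u,Du),\qquad\Box=\cD^*\cD=DD^*+D^*D. $$

\subsection{The basic estimate}

\begin{prop}\label{Basic}
If $R$ is large, then for $1$-forms $u$ and $2$-forms $z$,
$$ \|u\|_*+\|\mu\tau u_+\|\lesssim\|\cD u\|,\qquad\|z\|_*+\|\mu\tau z\|\lesssim\|D^*z\| . $$
\end{prop}

\begin{proof}
Since $c_j=o(1)w$, we may assume that $c_j=0$ and that all functions are real.

\emph{The identity.} Expanding the squares gives
$$ \|\cD u\|^2=\|\Delta u\|^2+\cQ(u),\qquad\cQ(u)=\sum_{j,k}\langle[\Delta_k,\Delta_j^*]u_j,u_k\rangle. $$
Let $\delta=\nabla-\nabla\varphi$ and $\zeta=(\zeta_1,\zeta_2)=(\delta_1u_1,\delta_2u_2)$. We claim that
\begin{equation}\label{Bochner}
\cQ=\int\Big(4\nabla^2\varphi(\zeta,\zeta)+4\sum_kd(\Delta_k\varphi)(\zeta)\,u_k+\sum_{j,k}M_{jk}u_ju_k\Big)e^{-\varphi},
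\end{equation}
where $M_{jk}=\Delta_j\Delta_k\varphi-2|\nabla_j\nabla_k\varphi|^2$ for $j\neq k$, and $M_{jj}$ is the same expression minus $2\Ric(\nabla_j\varphi,\nabla_j\varphi)$.

For $j\neq k$, let $a$ and $b$ be orthonormal indices in the factors $j$ and $k$. Then $\Delta_j^*=\delta_a\delta_a$ and $[\Delta_k,\delta_a]=-2\nabla_b\varphi_{ab}+\varphi_{abb}$. Hence, as operators,
$$ [\Delta_k,\Delta_j^*]=-4\nabla_b\varphi_{ab}\delta_a+2\varphi_{abb}\delta_a-2\nabla_b\varphi_{aab}+\varphi_{aabb}-2\varphi_{ab}\varphi_{ab}, $$
and one uses $\nabla_b^*=-\delta_b$. For $j=k$, start from the usual Carleman identity in the $j$-th variable, with $f=e^{-\varphi/2}u_j$:
$$ \|\Delta_j^*u_j\|^2-\|\Delta_ju_j\|^2=\int4\nabla_j^2\varphi(\nabla_jf,\nabla_jf)+\big(\nabla_j^2\varphi(\nabla_j\varphi,\nabla_j\varphi)-\Delta_j^2\varphi\big)f^2 . $$
Substitute $e^{-\varphi/2}\zeta_j=\nabla_jf-\frac12f\nabla_j\varphi$, integrate by parts and use Bochner's formula. This proves \eqref{Bochner}.

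\emph{Negligible terms.} Put $\cN=\|u\|_*+\|\mu\tau u_+\|$ and
$$ Y=\zeta_1-\zeta_2=(V-V\varphi)u_++\tfrac12Xu_- . $$
By \eqref{Ell}, $\cN$ dominates the norms of $\mu\nabla u_+$, $\mu Y$, $(w/\tau)\nabla u$ and $(w/\tau)\zeta$. So a term contributes $o(1)\cN^2$ to \eqref{Bochner} if it is bounded by $o(1)$ times
$$ \mu^2\tau^2u_+^2+\mu^2\tau(|Y|+|Xu|)|u_+|+\mu w(|\zeta|+|\nabla u|)|u_+|+\frac{w^2}\tau|\zeta||u|+w^2|u|^2 . $$
We call such a term negligible.

We have $\Delta_k\varphi=\beta(\sigma)+\mu^2e_k$, with $\beta$ independent of $k$ and $|\beta'|\lesssim\mu^2\nu^2R^{-2}$. Moreover $|d\sigma(\zeta)|\leq r|Y|$. By \eqref{Geom}, the second term in \eqref{Bochner} is therefore bounded by a constant times
$$ \mu^2\nu^2R^{-2}r|Y||u_+|+\mu^2\nu\rho^2r|\zeta||u_+|+\mu^2\nu\rho^3r^2|\zeta||u| , $$
which is negligible.

Next apply $\Delta_1$ to the identity $|\nabla_1\varphi|^2=|\nabla_2\varphi|^2$. Bochner's formula gives
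$$ |\nabla_1^2\varphi|^2+\Ric(\nabla_1\varphi,\nabla_1\varphi)-|\nabla_1\nabla_2\varphi|^2=-\nabla_1\varphi\cdot X\Delta_1\varphi=O(\mu^4\rho^3r^3). $$
Also $\Delta_1(\Delta_1-\Delta_2)\varphi=O(\mu^2\nu^2\rho^3r)$. Thus $M_{11}-M_{12}=o(1)w^2$, and likewise for $M_{22}$. Finally
$$ M_{12}=-2n\mu^4+O(\mu^4\nu^2r^2R^{-2}+\mu^2\nu^3R^{-2}). $$
Hence the third term in \eqref{Bochner} equals $-2n\mu^4u_+^2$, up to negligible terms.

\emph{The main term.} Let $J$ be the Jacobi field with end values $\zeta_1,\zeta_2$, along the geodesic parametrized by $[0,1]$. Put $\kappa=\rho^{2+2\eps}$, and let $\perp$ denote the component normal to the geodesic. By the second variation formula, (H2) and $\kappa r^2\lesssim1$,
$$ \nabla^2\sigma(\zeta,\zeta)\geq\int_0^1|J'|^2+c\kappa r^2|J^\perp|^2\geq\tfrac{11}{12}|Y|^2+c'\kappa r^2\sum_j|\nabla_j^\perp u_j|^2 . $$
Moreover $\nabla^2\varphi\geq\mu^2\nabla^2\sigma$. Integration by parts and \eqref{DivX} give
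\begin{align}
\|\mu(V-V\varphi)u_+\|^2&=\|\mu Vu_+\|^2+\int\Div(\mu^4\nabla_1\sigma)u_+^2e^{-\varphi}\notag\\
&=\|\mu Vu_+\|^2+n\|\mu^2u_+\|^2+o(1)\cN^2,\label{Plus}\\
\langle\mu^2(V-V\varphi)u_+,Xu_-\rangle&=-\langle\mu^2u_+,\Delta_-u_-\rangle+o(1)\cN^2 .\notag
\end{align}
Put $\mathcal G=\sum_j\|\kappa^{1/2}\mu r\nabla_j^\perp u_j\|^2$. We have shown that
\begin{multline*}
\cQ\geq\tfrac{11}3\|\mu Vu_+\|^2+\tfrac{5n}3\|\mu^2u_+\|^2+\tfrac{11}{12}\|\mu Xu_-\|^2\\
-\tfrac{11}3\|\mu^2u_+\|\,\|\Delta_-u_-\|+c\,\mathcal G-o(1)\cN^2 .
\end{multline*}
Since $\frac{11}3ab\leq4a^2+\frac9{10}b^2$ and $5n/3\geq5$, it follows that
\begin{equation}\label{Pos}
\cQ+\tfrac9{10}\|\Delta_-u_-\|^2\geq c\,\mathcal P-o(1)\cN^2,
\end{equation}
where $\mathcal P=\|\mu Vu_+\|^2+\|\mu^2u_+\|^2+\|\mu Xu_-\|^2+\mathcal G$.

\emph{Recovering the norm.} We claim that
\begin{equation}\label{Rec}
\cN^2\lesssim\mathcal P+\|\Delta u\|^2+o(1)\cN^2 .
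\end{equation}
The right-hand side controls $\|\mu\tau u_+\|^2$ by \eqref{Plus}, because $|V\varphi|=\mu^2r$. It then controls $\|\mu Xu\|^2$ by \eqref{Ell}, and $\|\rho u\|^2$ by \eqref{Hardy}.

It remains to bound $wu_j$. Take $j=2$ and fix $x$. Rellich's identity with the vector field $e^{-\varphi}\nabla_2\sigma$ reads
$$ \frac12\int\mu^2r^2\big(|\partial_ru_2|^2-|\nabla_2^\perp u_2|^2\big)e^{-\varphi}dy=\int\big(r\,\partial_ru_2\,\Delta_2u_2+O(|\nabla_2u_2|^2)\big)e^{-\varphi}dy . $$
Integrating the divergence of $\mu^4r^2u_2^2e^{-\varphi}\nabla_2\sigma$ gives
$$ \int\mu^6r^4u_2^2e^{-\varphi}dy\lesssim\int\big(\mu^2r^2|\partial_ru_2|^2+\nu\tau^2u_2^2\big)e^{-\varphi}dy . $$
Multiply both by $\kappa(x)$, integrate in $x$ and use \eqref{Ell}. We get
$$ \|wu_2\|^2\lesssim\mathcal G+\|\Delta u\|^2+\|(\kappa\nu)^{1/2}\tau u_2\|^2 . $$
Now $\kappa\nu\tau^2\leq w^2/\jp r^2$. The last term can thus be absorbed where $r$ exceeds a large constant, and elsewhere it is $O(\|\rho u\|^2)$. The case $j=1$ is symmetric, and \eqref{Rec} follows.

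By \eqref{Pos} and \eqref{Rec},
$$ \cQ(u)+\tfrac9{10}\|\Delta_-u_-\|^2+\tfrac1{100}\|\Delta u\|^2\gtrsim\cN^2. $$
As $\|\Delta_-u_-\|\leq\|\Delta u\|$, the first estimate follows. For the second, apply this inequality to $(z,0)$ and $(0,z)$. Then use $\|\Delta_-z\|^2\leq\frac12\|\Delta z\|^2$ and $\|D^*z\|^2=\|\Delta z\|^2+\cQ(z,0)+\cQ(0,z)$.
\end{proof}

\subsection{Estimates in degree zero}\label{Sec:Min}

In degree $0$ the operator $D$ has a large kernel, and we need an estimate on its orthogonal complement. We first record some commutator bounds.

\begin{lemma}\label{Weights}
Let $\omega$ be one of $\mu^{\pm1}$, $\jp w^{\pm1}$. For $1$-forms $u$ and $2$-forms $z$,
\begin{equation}\label{Twist}
\begin{aligned}
\|(\omega D^*\omega^{-1}-D^*)u\|&\leq o(1)\|\cD u\|,\\
\|(\omega D^*\omega^{-1}-D^*)z\|&\leq o(1)\|D^*z\| .
\end{aligned}
\end{equation}
If $\{\alpha,\beta\}=\{\mu,\jp w^{-1}\}$ and $X'$ is $X_a$ or $X_a^*$, then
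\begin{equation}\label{XComm}
\|\alpha[X',D^*]\beta u\|\lesssim\|\cD u\| .
\end{equation}
\end{lemma}

\begin{proof}
The function $\gamma=\log\omega$ satisfies
$$ |\nabla\gamma|=o(1)\mu,\quad|\nabla^2\gamma|=o(1)\mu\tau,\quad\tau|X\gamma|+|\nabla X\gamma|+\rho^2r|\nabla\gamma|=o(1)w . $$
For $\omega=\mu^{\pm1}$, this is because $X\gamma=0$ and $|\nabla^k\gamma|\lesssim(\nu/R)^k$. For $\omega=\jp w^{\pm1}$, we have $|\nabla^k\gamma|\lesssim\min(1,w)(\nu/\jp r)^k$ and $|X\gamma|+|\nabla X\gamma|/\nu\lesssim\min(1,w)\rho$. One then uses $w\leq\rho(\mu\jp r)^3$ and \eqref{Key}.

On $1$-forms, the expression in \eqref{Twist} equals
$$ -2V\gamma\cdot Y-X\gamma\cdot(\zeta_1+\zeta_2)+\sum_j(|\nabla_j\gamma|^2-\Delta_j\gamma)u_j . $$
In the sum, the coefficient of $u_+$ is $o(1)\mu\tau$. That of $u_-$ is $V\gamma\cdot X\gamma-\Delta_-\gamma$, which is $o(1)w$ by \eqref{DivX}. So the first bound in \eqref{Twist} follows from Proposition \ref{Basic}. On $2$-forms the expression is $o(1)(\mu|\nabla z|+\mu\tau|z|)$, which gives the second.

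For \eqref{XComm}, note that $X_a$ commutes with $\varphi$, that $X_a^*=-X_a+O(\rho)$, and that $X\log\beta=O(\rho)$. By \eqref{Comm} and (H4), the function to be estimated is bounded by a constant times
$$ \frac\mu{\jp w}\Big(\rho\big(|\nabla Xu|+\tau|Xu|\big)+\rho^2\jp r\big(|\nabla^2u|+\tau|\nabla u|+\tau^2|u|\big)+\rho^{3/2}|u|\Big). $$
By \eqref{Key}, $\rho\tau\lesssim\jp w$ and $\mu\rho^2\jp r\tau^2=\rho^{1-\eps}\tau w\lesssim w\jp w$. We conclude with \eqref{Ell}, \eqref{EllX}, \eqref{Hardy} and Proposition \ref{Basic}.
\end{proof}

\begin{lemma}\label{Dense}
The operator $\Box$ is essentially self-adjoint on $C_0^\infty$, with a bounded inverse. Let $\omega$ be $\mu$ or $\jp w$, and let $v\in D^*C_0^\infty$ have degree $0$. Then there is a $1$-form $u\in C_0^\infty$ with
\begin{equation}\label{Prim}
D^*u=v,\qquad\|\cD(\omega u)\|\leq3\|\omega v\| .
\end{equation}
\end{lemma}

\begin{proof}
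Let $A=A'=\cD$ on $1$-forms, or let $A=D^*$ and $A'=\omega D^*\omega^{-1}$ on $2$-forms. We show that $A^*A'C_0^\infty$ is dense in $L^2$. In this qualitative statement constants may depend on $R$ and $\inf\rho$, so that $\nu^3\tau\leq Cw$.

Suppose that $f\in L^2$ and $A'^*Af=0$. This equation is elliptic, so $\tau^{-i}\nabla^if\in L^2$ for all $i$. Let $\chi=(1+\nu/k)^{-K}$. For $K$ fixed and large, $\chi f$ decays fast enough as $r\to R$ to justify integration by parts and approximation by test forms; at infinity we use the completeness of $Z$. Hence
$$ \langle\chi A\chi^{-1}(\chi f),\chi^{-1}A'\chi(\chi f)\rangle=0 . $$
The first two derivatives of $\log\chi$ are $O(\nu^3/k)$. By Proposition \ref{Basic} and \eqref{Twist}, both entries differ from $A(\chi f)$ by at most $\frac14\|A(\chi f)\|$ when $k$ is large. Thus $A(\chi f)=0$, and $f=0$.

Since $\Box\geq c(\inf w)^2>0$, the first assertion follows. For the second, write $v=D^*f$ with $f\in C_0^\infty$, and take $u=f+D^*z$. By density we can choose $z\in C_0^\infty$ so that $\|D(\omega u)\|$ is as small as we please. Moreover $\|D^*(\omega u)\|\leq\|\omega v\|+o(1)\|\cD(\omega u)\|$ by \eqref{Twist}.
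\end{proof}

\begin{prop}\label{Zero}
If $v\in D^*C_0^\infty$ has degree $0$, then $\|v\|_*\lesssim\|Dv\|+\|v\|$.
\end{prop}

\begin{proof}
The bound for $\Delta v$ is clear. Let $\omega=\jp w$ and take $u$ as in \eqref{Prim}. Since $\omega^2-w^2$ is constant,
$$ \|wv\|^2=\langle Dv,w^2u\rangle+\big\langle\omega v,(\omega D^*\omega^{-1}-\omega^{-1}D^*\omega)\omega u\big\rangle . $$
By Proposition \ref{Basic} and \eqref{Twist}, the right-hand side is at most $C\|Dv\|\|\omega v\|+o(1)\|\omega v\|^2$. Therefore
\begin{equation}\label{wv}
\|\omega v\|\lesssim\|Dv\|+\|v\| .
\end{equation}

Next write $X_av=v_1+v_2$, with $v_1=D^*X_au$ and $v_2=[X_a,D^*]u$. By \eqref{XComm}, $\|\mu v_2\|\lesssim\|\omega v\|$. Apply Lemma \ref{Dense} to $v_1$ with the weight $\mu$. This gives $f\in C_0^\infty$ with $\mu v_1=\mu D^*\mu^{-1}f$ and $\|\cD f\|\leq3\|\mu v_1\|$. By \eqref{Twist},
$$ \|\mu v_1\|^2\leq|\langle X_av,D^*\mu f\rangle|+\big(o(1)\|\mu X_av\|+\|\mu v_2\|\big)\|\mu v_1\| . $$
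Furthermore
$$ \langle X_av,D^*\mu f\rangle=\langle Dv,X_a^*\mu f\rangle+\langle\omega v,\omega^{-1}[X_a^*,D^*]\mu f\rangle . $$
By \eqref{Hardy} and \eqref{XComm}, this is $O\big((\|Dv\|+\|\omega v\|)\|\cD f\|\big)$. Hence $\|\mu X_av\|\lesssim\|Dv\|+\|\omega v\|$, and we conclude by \eqref{wv}.
\end{proof}

\section{$L^p$ estimates}\label{Sec:Lp}

\subsection{An embedding}

The control of $\mu Xv$ allows us to freeze the coefficients of $\Delta_1-\Delta_2$ on cells which are long in the direction of the diagonal. On those cells Lemma \ref{ST} applies.

\begin{prop}\label{Embed}
For all $\Lambda\geq1$ and $v\in C_0^\infty(N)$,
$$ \|e^{-\varphi/2}v\|_{L^{p_*}_xL^2_y}\lesssim\Lambda^\theta\|v\|+\Lambda^{\theta-1}\|v\|_* . $$
The same holds with $x$ and $y$ exchanged.
\end{prop}

\begin{proof}
Put $f=e^{-\varphi/2}v$. If $f$ is smoothly cut off to the region $\tau^2\lesssim\Lambda$, its $H^2$ norm is $O(\Lambda\|v\|+\|\Delta v\|)$ by \eqref{Ell}. There the result follows from the Gagliardo--Nirenberg inequality in $x$ and Minkowski's inequality.

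In the region $\tau^2\geq\Lambda$, put
$$ \Lambda_1=\Lambda+\rho\tau^2/\mu\lesssim\tau^2,\qquad L=c\tau/\Lambda_1, $$
with $c$ a small constant. Note that $\rho L\leq c\mu/\tau$. We use the coordinates $(x,s)$ on $N$ given by $y=\exp_x\sum s_aE_a(x)$. Then $r=|s|$, the Jacobian is comparable to $1$, and $E_a'\varphi=\mu^2s_a$.

Cover the region by cells
$$ \{d(x,x_0)\leq L,\ |s-s_0|\leq c/\mu\}, $$
whose doubles have bounded overlap. To do so, fix a dyadic value of $\tau$, then choose a net in $x$ and a net in $s$. The functions $\rho,\mu,\tau,\Lambda_1$ are comparable to constants on each doubled cell. Let $\chi$ be a cutoff adapted to a cell, and $F=\chi f$.

Take normal coordinates at $x_0$ with $\partial_{x_a}=E_a(x_0)$. Then
$$ X_a=\partial_{x_a}+O(\rho L)\partial_x+\Gamma_a^b\partial_{s_b},\qquad E_a'=G_a^b\partial_{s_b}. $$
The matrices $\Gamma$ and $G$ are smooth at scale $1/\rho$, and they equal $0$ and $I$ when $s=0$. So $\Gamma=O(\rho r)$, their $x$-derivatives are $O(\rho^2r)$, and their $s$-derivatives are $O(\rho)$. Consequently they vary by $O(\rho/\mu)$ on the cell. Let $X_a^0$ and $E_a'^0$ be the fields frozen at the centre. Then
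\begin{equation}\label{Freeze}
X_a-X_a^0=O(\mu/\tau)X+O(\rho/\mu)\partial_s,\qquad E_a'-E_a'^0=O(\rho/\mu)\partial_s .
\end{equation}
We also have $|X\chi|\lesssim\Lambda_1/\tau$ and $|E'\chi|\lesssim\mu$, while $XX\chi$ and $E'X\chi$ are $O(\Lambda_1)$.

Conjugation by the weight gives
$$ e^{-\varphi/2}(\Delta_1-\Delta_2)e^{\varphi/2}=\sum_a(X_a-2E_a'-\mu^2s_a)X_a+O(\rho)\nabla+O(\rho\tau). $$
Let $T=\sum_a(X_a^0-2E_a'^0-\mu_0^2s_{0,a})X_a^0$ be the frozen operator, where $\mu_0=\mu(s_0)$. Let $(\xi,\eta)$ be dual to $(x,s)$, and put $\tilde\xi=\xi+\Gamma\eta$, with $\Gamma$ and $G$ now frozen. The symbol of $T$ is
\begin{equation}\label{Symbol}
-|\tilde\xi|^2+2G\eta\cdot\tilde\xi-i\mu_0^2s_0\cdot\tilde\xi .
\end{equation}
On the cell, $\mu^2s=(1+O(1/R))\mu_0^2s_0+O(\mu)$. By \eqref{Symbol}, the term $O(1/R)\mu_0^2s_0\cdot X^0F$ can be absorbed in $\|TF\|_{L^2}$. The other errors are estimated by \eqref{Freeze}, the bounds on $\chi$, and $\rho\tau^2/\mu\leq\Lambda_1$. We obtain
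$$ \Lambda_1\|F\|_{L^2}+\|TF\|_{L^2}+\mu_0\|X^0F\|_{L^2}\lesssim\|\mathcal R\,1_{\supp\chi}\|, $$
where the norms on the left are unweighted and
$$ \mathcal R=|\Delta v|+\mu|Xv|+\frac\mu\tau|\nabla Xv|+\Lambda_1\big(|v|+\tau^{-1}|\nabla v|+\tau^{-2}|\nabla^2v|\big). $$

Let $e$ be a unit vector parallel to $s_0$. We have $\tau|e\cdot\tilde\xi|\lesssim\mu_0^2|s_0\cdot\tilde\xi|+\mu_0|\tilde\xi|$. In view of \eqref{Symbol}, Lemma \ref{ST} applies in the variable $x$, for each $\eta$. By the inequalities of Plancherel and Minkowski,
$$ \|F\|_{L^{p_*}_xL^2_s}\lesssim\|b\,\mathcal R\,1_{\supp\chi}\|,\qquad b=\Lambda_1^{\theta-1}\min(1,\Lambda_1/\tau^2)^{\theta/n}\leq\Lambda^{\theta-1}. $$
Since $p_*\geq2$, we may sum the squares of these bounds over the cells. Then apply \eqref{EllX} with the weight $b\mu/\tau$, and \eqref{Ell} with the weight $b\min(1,\Lambda_1/\tau^2)$. The total is at most a constant times
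$$ \Lambda^{\theta-1}\|v\|_*+\|b\Lambda_1v\| . $$
Where $\rho\tau^2/\mu\leq\Lambda$ we have $b\Lambda_1\lesssim\Lambda^\theta$. Elsewhere
$$ b\Lambda_1\lesssim\Lambda^{\theta-1}\rho^{\theta/n}\,\rho\tau^2/\mu\leq\Lambda^{\theta-1}w, $$
because $\eps\leq\theta/n$. This ends the proof.
\end{proof}

\subsection{The solution operator}

\begin{prop}\label{Solve}
For $1$-forms $f_1\in\cY'$ and $f_2\in L^2$,
$$ \|\cD\Box^{-1}(f_1+f_2)\|_{L^2\cap\cY}\lesssim\|f_1\|_{\cY'}+(1+\sup w^{-1})\|f_2\| . $$
\end{prop}

\begin{proof}
For test forms, $DD^*u$ and $D^*Du$ are orthogonal. Propositions \ref{Basic} and \ref{Zero} therefore give
$$ \|u\|_*\lesssim\|\Box^{1/2}u\|,\qquad\|\cD u\|_*\lesssim\|\Box u\|+\|\cD u\| . $$
These bounds extend to the domain of $\Box$ by Lemma \ref{Dense}. Let $S$ be the identity or the isometry $\cD\Box^{-1/2}$. If $u$ has its $\Box^{1/2}$-spectrum in $[0,\Lambda]$, with $\Lambda\geq1$, then Proposition \ref{Embed} yields
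$$ \|e^{-\varphi/2}Su\|_{L^{p_*}_xL^2_y}\lesssim\Lambda^\theta\|u\| . $$
Decompose the spectrum dyadically, and interpolate by the real method with the trivial $L^2$ bound. Since $\theta>1/2$ and the Lorentz space $L^{p',2}$ is contained in $L^{p'}$, we get
\begin{equation}\label{Half}
\|Su\|_{\cY}\lesssim\|(1+\Box)^{1/4}u\| .
\end{equation}
In particular, for $f=f_1+f_2$,
$$ \|\cD\Box^{-1}f\|_{L^2\cap\cY}\lesssim\|\Box^{-1/2}f\|+\|(1+\Box)^{-1/4}f\| . $$
The second term is $O(\|f_1\|_{\cY'}+\|f_2\|)$, by the dual of \eqref{Half} with $S$ the identity. For the first term, use the dual of $\|u\|_{\cY}+\|wu\|\lesssim\|\Box^{1/2}u\|$, which follows from \eqref{Hardy} and Proposition \ref{Basic}.
\end{proof}

Given $\tilde q_1,\tilde q_2\in L^{n/2}(Z)$, let $D-Q$ be the complex obtained by replacing $\mathcal L_j$ by $\mathcal L_j-\tilde q_j$. By H\"older's inequality, $Q:\cY\to\cY'$ has norm $O(\max_j\|\tilde q_j\|_{L^{n/2}})$.

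\begin{thm}\label{Correct}
There are $R_0$ and $\delta_0>0$, depending only on $n$ and the $C_k$, with the following property. Let $R\geq R_0$ and $\|\tilde q_j\|_{L^{n/2}}\leq\delta_0$. Let $U_0\in L^2\cap\cY$ have degree $0$, and suppose that $(D-Q)U_0=f_1+f_2\in\cY'+L^2$. Then there is $U\in H^1_{\rm loc}(N)$ with $(D-Q)U=0$ and
$$ \|U-U_0\|\lesssim\|f_1\|_{\cY'}+(1+\sup w^{-1})\|f_2\| . $$
\end{thm}

\begin{proof}
Put $K=D^*\Box^{-1}$ and $K'=D\Box^{-1}$. Both map $\cY'+L^2$ to $L^2\cap\cY$. For small $\delta_0$, the operators $KQ$ and $K'^*Q$ have norm at most $1/2$ on $\cY$.

The function $H=U_0-KDU_0$ belongs to $L^2\cap\cY$, and $DH=0$. Indeed, $\Box^{-1}$ commutes with $DD^*$ on test forms, by essential self-adjointness. For a test $1$-form $u$, we can approximate $K^*D^*u$ by test forms in the graph norm of $\cD$, and therefore
$$ \langle KDU_0,D^*u\rangle=\langle U_0,D^*\Box^{-1}DD^*u\rangle=\langle U_0,D^*u\rangle . $$
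Let $U\in L^2\cap\cY$ solve $U=H+KQU$. Then
$$ U-U_0=KQ(U-U_0)-K(f_1+f_2), $$
and the estimate follows from Proposition \ref{Solve}.

It remains to see that $e=(D-Q)U$ vanishes. For fixed $H$, the function $U$ depends continuously in $L^2\cap\cY$ on $\tilde q_j\in L^{n/2}$. So we may assume that the $\tilde q_j$ are bounded. Then $QU\in L^2$ and $e=-D^*D\Box^{-1}QU\in L^2$. Hence $D^*e=0$. Also $De=Qe$, because $(D-Q)^2=0$. For test forms $u$ this gives $\langle e,\Box u\rangle=\langle Qe,Du\rangle$, that is $e=K'^*Qe$. Thus $e\in\cY$, and $e=0$.

Finally, $DU=QU\in\cY'\subset H^{-1}_{\rm loc}$, so that $U\in H^1_{\rm loc}$.
\end{proof}

\section{Relation with the Calder\'on problem}

We now prove Theorem \ref{Main}. We put $q=q_2-q_1$, and all pairings in this section are bilinear.

\subsection{Reduction to a local inequality}\label{Sec:Loc}

Enlarge $M$ to a smooth manifold $\widehat M$ by pushing out a small disc compactly contained in $\Gamma$. Extend the metric smoothly and the potentials by zero. Fix a ball $B_0$ compactly contained in the added region.

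By adding the same smooth function supported in $B_0$ to both potentials, we can make $L_j:H_0^1(\widehat M)\to H^{-1}(\widehat M)$ invertible for $j=1,2$. Indeed, $L_j$ is symmetric and Fredholm of index zero. If $u\neq0$ is in its kernel, unique continuation provides $b\in C_0^\infty(B_0)$ with $\int bu^2\neq0$. Adding a small multiple of $b$ lowers the dimension of that kernel without raising the other one. Let $G_j=L_j^{-1}$.

Let $\cO$ be the component containing $B_0$ of the largest open subset of the interior of $\widehat M$ on which $q=0$. Let $F\in L^2(B_0)$. By assumption, $G_1F|_M$ has the same local Cauchy data as some solution of $L_2$ in $M$. Gluing this solution to $G_1F$ outside $M$ produces $G_2F$. By unique continuation,
\begin{equation}\label{Equal}
G_2(qG_1F)=G_2F-G_1F=0\quad\text{in }\cO .
\end{equation}

Suppose that $\cO$ is not the whole interior. Then some interior point $x_0\in\partial\cO$ is touched by a coordinate ball contained in $\cO$. We shall show that $q=0$ near $x_0$, which is a contradiction.

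Choose linear coordinates in which $g$ is Euclidean at $x_0$. Take a very small round ball tangent at $x_0$ from inside $\cO$, dilate it to the unit ball, and invert in the unit sphere. A conformal change of $g$ multiplies solutions and $q$ by smooth positive functions, and it preserves \eqref{Equal}. We may thus assume that $|x_0|=1$, that $g$ is as close as we wish in $C^2$ to the Euclidean metric on $B(x_0,1/2)$, and that in this ball
\begin{equation}\label{Ext}
\{|x|\geq1\}\setminus\{x_0\}\subset\cO .
\end{equation}

\begin{lemma}\label{Transfer}
For every small ball $B$ centred at $x_0$, there is a concentric ball $B''$ with the following property. For each $u\in\cH_1(B)$ there is $z\in H^1(B'')$ with
$$ L_2z=qu,\qquad z=0\text{ in }\cO\cap B'',\qquad\|z\|_{H^1(B'')}\lesssim\|u\|_{L^2(B)} . $$
The same holds with $L_1$ and $L_2$ exchanged.
\end{lemma}

\begin{proof}
Let $\|u\|_{L^2(B)}=1$ and $B'=\frac12B$. Let $\vartheta\in C_0^\infty(B)$ equal $1$ near $\overline{B'}$. For $a\in L^2(B')$, apply \eqref{Small} to $G_1a$ in the complement of $\overline{B'}$. This gives $m>0$ such that, for all $k\geq0$,
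$$ \Big|\int au\Big|=\Big|\int G_1a\,[\Delta_g,\vartheta]u\Big|\leq2^{-k}\|a\|_{L^2}+C2^{mk}\|G_1a\|_{L^2(B_0)} . $$
By the Hahn--Banach theorem there are $F_k\in L^2(B_0)$ with
$$ \|u-G_1F_k\|_{L^2(B')}\leq2^{-k},\qquad\|F_k\|_{L^2}\lesssim2^{mk}, $$
and we may take $F_0=0$. Put $u_k=G_1(F_{k+1}-F_k)$ and $z_k=G_2(qu_k)$. Then $z_k=0$ in $\cO$ by \eqref{Equal}. Moreover $\|z_k\|_{H^1}\lesssim2^{mk}$ and $\|u_k\|_{H^1(B'/2)}\lesssim2^{-k}$.

Apply Theorem \ref{Carleman}, with $\phi=|x|^2-1$, to $z_k$ multiplied by a cutoff near $x_0$. By \eqref{Ext}, $\phi_A\leq0$ on $\supp q$, and $\phi_A\leq-c<0$ on the support of the commutator term. On a small ball around $x_0$ where $\phi_A>-\delta$, we get
$$ \|z_k\|_{L^{p'}}\lesssim e^{\delta t}\big(2^{-k}+e^{-ct}2^{mk}\big). $$
Take $e^{ct}\simeq2^{(m+1)k}$ and $\delta=c/(2m+2)$. The right-hand side is then $O(2^{-k/2})$. By Caccioppoli's inequality, $z=\sum z_k$ converges in $H^1$ of a smaller ball $B''$.
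\end{proof}

\begin{prop}\label{Local}
There are a ball $B\subset B(x_0,1/4)$ centred at $x_0$, a function $\chi\in C_0^\infty(B)$ equal to $1$ near $x_0$, and an open set $S\Subset B\cap\{|x|<1\}$, such that
\begin{equation}\label{Ineq}
|I(U)|\leq C_*\|U\|_{L^2(S\times S)},\qquad\text{where }I(U)=\int\chi q\,U(y,y)\,dV_g,
\end{equation}
for all $U\in\cH_1(B)\otimes\cH_2(B)$.
\end{prop}

\begin{proof}
Join $B_0$ to a point of $\{|x|>1\}\cap\partial B(x_0,1/4)$ by a path in $\cO$. Let $B_1$ be a small ball centred at $x_0$ whose closure misses this path, and put $B=3B_1$. Take $B''$ from Lemma \ref{Transfer} applied to $B_1$, and take $\chi\in C_0^\infty(B'')$.

The set $S_0=\supp\nabla\chi\setminus\cO$ is compact in $\{|x|<1\}$. For $v\in\cH_2(B)$, put $F_v=1_{S_0}[\Delta_g,\chi]v$. Green's formula and Lemma \ref{Transfer} give
$$ \int\chi quv=\int zF_v,\qquad u\in\cH_1(B_1). $$
So the functional $u\mapsto\int\chi quv$ is represented by some $a_1\in L^2(B_1)$ of norm $O(\|F_v\|_{L^2})$. We must move its support away from $x_0$.

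If $u=G_1F$ with $F\in L^2(B_0)$, we can take $z=G_2(qu)$ in the last identity. The functional then equals $\int qu\,G_2F_v$. The function $G_2F_v$ is a solution of $L_2$ in a fixed neighbourhood of $x_0$. Apply Lemma \ref{Transfer} to it, with the operators exchanged, and let $z'$ be the resulting function. For a suitable fixed cutoff $\chi'$ equal to $1$ near $x_0$,
$$ \int\chi quv=\int(1-\chi')qu\,G_2F_v+\int z'[\Delta_g,\chi']u=:\langle a_2,u\rangle . $$
The distribution $a_2\in H^{-1}$ has norm $O(\|F_v\|_{L^2})$. It vanishes in $\cO$ and in a fixed neighbourhood of $x_0$.

The function $\Phi=G_1(a_1-a_2)$ vanishes in $B_0$. By unique continuation, it vanishes in the component of $\cO\setminus\overline{B_1}$ containing $B_0$. This component contains $\{|x|\geq1\}\cap B\setminus\overline{B_1}$. Let $\vartheta\in C_0^\infty(2B_1)$ equal $1$ near $\overline{B_1}$. For every $u\in\cH_1(B)$ we have $\langle L_1(\vartheta\Phi),u\rangle=0$, that is
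$$ \int\chi quv=\langle\vartheta a_2-[\Delta_g,\vartheta]\Phi,u\rangle . $$
The distribution on the right is supported in a fixed compact subset of $B\cap\{|x|<1\}$. Hence
$$ \Big|\int\chi quv\Big|\lesssim\|u\|_{H^1(S_1)}\|v\|_{H^1(S_1)} $$
for some open set $S_1\Subset B\cap\{|x|<1\}$.

Choose $S$ with $S_1\Subset S\Subset B\cap\{|x|<1\}$. By Lemma \ref{Trace}(i), this bilinear form extends to a Hilbert--Schmidt form on $\cH_1(S)\times\cH_2(S)$. This gives \eqref{Ineq} for finite sums of products. The general case follows by density and Lemma \ref{Trace}(ii).
\end{proof}

\subsection{A family of conformal metrics}

The problem is now local. Extend $g$ from $B(x_0,1/4)$ to a smooth metric on $\R^n$ which is close in $C^2$ to the Euclidean one. Extend the $q_j$ by zero outside that ball. Choose $\eta\in(0,1/4)$ so that
$$ \psi=|x|^2-1+\eta $$
satisfies $\psi\leq-\eta$ on $S$. Note that $\psi(x_0)=\eta$ and that $\psi\leq\eta$ on $\supp q$.

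Let $\Theta$ be a primitive of $2/(2+\jp t-t)$. Then
$$ \Theta''\simeq\Theta'^2\jp{t_+}^{-2},\qquad|\Theta^{(k)}|\lesssim\Theta'^k\quad(k\geq1). $$
Moreover $\Theta=-\log\jp t+O(1)$ for $t\leq0$, and $\Theta=t-\frac14\log\jp t+O(1)$ for $t\geq0$. On $Z=\{|x|<2\}$ and for $\lambda\geq1$, define the complete metric
$$ g_\lambda=e^{2F}g,\qquad F=\Psi(|x|^2)=-A+\log\lambda+\Theta(\lambda\psi)-\log(4-|x|^2). $$
Let $r_\lambda$ be its distance function. On $\{\psi\leq-\eta\}$, the function $F+A$ is bounded uniformly in $\lambda$. So we can fix $A$ so large that
\begin{equation}\label{Incl}
B\times B\Subset\{r_1<1/4\},\qquad S\times S\subset\{r_\lambda<1/4\}\quad\text{for all }\lambda\geq1 .
\end{equation}
Given $R$, put
$$ \ell=e^{-F}/R,\qquad h=\ell^{-2}g=R^2g_\lambda,\qquad\rho=\ell\,\Psi'(|x|^2). $$
The tube $N$ of Section \ref{Sec:L2} is then $\{r_\lambda<1\}$.

\begin{lemma}\label{Hyp}
For large $R$, the hypotheses \emph{(H1)--(H3)} hold, with constants independent of $\lambda$ and $R$.
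\end{lemma}

\begin{proof}
Put $t=\lambda\psi$. We have
$$ \Psi'\geq\tfrac14,\qquad|\Psi^{(k)}|\lesssim\Psi'^k,\qquad\Psi''\gtrsim\Psi'^2\jp{t_+}^{-2}, $$
and $\Psi'\simeq1$ for $|x|\leq1/2$. Also
$$ \rho R=e^{A-\Theta(t)}\big((4-|x|^2)\Theta'(t)+\lambda^{-1}\big)\lesssim e^{-t_+/2}, $$
and $\inf\rho>0$ for each $\lambda$ and $R$. Take for $(E_a)$ a fixed orthonormal frame of $g$ multiplied by $\ell$. Then (H1) follows.

For a plane $\Pi$, the formula for a conformal change gives
\begin{align*}
-\ell^{-2}\Sec_h(\Pi)&=-\Sec_g(\Pi)+\operatorname{tr}_\Pi\nabla^2F+|dF|^2_{\Pi^\perp}\\
&\geq\Psi'+\Psi''\big|d|x|^2\big|^2_\Pi+\Psi'^2\big|d|x|^2\big|^2_{\Pi^\perp} .
\end{align*}
Thus $-\Sec_h\gtrsim\rho^2\jp{t_+}^{-2}\gtrsim\rho^2(\rho R)^\eps$. This gives (H2) for large $R$.

Since $n\geq3$, some plane is orthogonal to $dF$, and so $-\Scal_h\gtrsim\rho^2$. The quadratic form of the conformal Laplacian and the $L^{p'}$ norm are conformally invariant. For $g$ on $Z$, the former dominates the square of the latter. Hence
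$$ \int\Big(|\nabla f|^2+\tfrac{n-2}{4(n-1)}\Scal_hf^2\Big)dV_h\gtrsim\|f\|^2_{L^{p'}(Z,h)}, $$
which implies (H3).
\end{proof}

Let $\delta_0$ be the corresponding constant in Theorem \ref{Correct}. Write $q_j=q_j^\sharp+q_j^\flat$, with $q_j^\sharp$ smooth and $\|q_j^\flat\|_{L^{n/2}}\leq\delta_0$. Put
$$ c_j=\tfrac{n-2}{4(n-1)}(\Scal_h-\ell^2\Scal_g)+\ell^2q_j^\sharp,\qquad\tilde q_j=\ell^2q_j^\flat . $$
Then $\|\tilde q_j\|_{L^{n/2}(Z,h)}\leq\delta_0$. Also $|c_j|+|\nabla c_j|\lesssim\rho^2$, so (H4) holds for large $R$, uniformly in $\lambda$. Conformal covariance gives
$$ (\Delta_h-c_j-\tilde q_j)\,\ell^{(n-2)/2}u=\ell^{(n+2)/2}L_ju . $$
Hence $U$ is a joint solution if and only if $(D-Q)\widetilde U=0$, where
$$ \widetilde U=(\ell(x)\ell(y))^{(n-2)/2}U . $$

\subsection{Shrinking the tube}

Let $\mathcal S_\lambda$ be the space of joint solutions on $\{r_\lambda<1\}$ such that $\widetilde U$ is square integrable, for the product measure of $g_\lambda$, on $\{r_\lambda<t\}$ for each $t<1$. It does not depend on $R$, and it contains the solutions given by Theorem \ref{Correct}.

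\begin{prop}\label{Runge}
The inequality \eqref{Ineq} holds for all $\lambda\geq1$ and all $U\in\mathcal S_\lambda$, with the same constant $C_*$.
\end{prop}

\begin{proof}
For $\lambda=1$ this follows from \eqref{Incl} and Proposition \ref{Local}. Since $\partial_\lambda F$ is bounded, it suffices to pass from $\lambda$ to any $\lambda'$ such that $\frac12g_\lambda\leq g_{\lambda'}\leq2g_\lambda$.

Let $U\in\mathcal S_{\lambda'}$. It is defined on $\{r_\lambda<1/2\}$, with $\widetilde U$ square integrable there. We work with the metric $h=R^2g_\lambda$ and let $R\to\infty$. Put $U_0=\vartheta(r_\lambda)\widetilde U$, where $\vartheta=1$ on $[0,1/3]$ and $\vartheta=0$ beyond $2/5$. By Caccioppoli's inequality $U_0\in H^1$, so $U_0\in L^2\cap\cY$ by \eqref{Hardy}. Moreover $(D-Q)U_0$ belongs to $L^2$ and is supported in $\{r_\lambda\geq1/3\}$.

The weight is $\varphi=R^2\beta(r_\lambda)$, where $\beta$ is a fixed increasing function. For fixed $\lambda$, all other factors are polynomial in $R$. So Theorem \ref{Correct} provides $U_R\in\mathcal S_\lambda$ with
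$$ \|\widetilde U_R-U_0\|\leq CR^Ce^{-R^2\beta(1/3)/2}. $$
As $\beta(1/4)<\beta(1/3)$, we get $U_R\to U$ in $L^2_{\rm loc}(\{r_\lambda<1/4\})$. By \eqref{Incl} and Lemma \ref{Trace}, both sides of \eqref{Ineq} pass to the limit.
\end{proof}

\subsection{End of the proof}

We now fix a large $R$ and let $\lambda\to\infty$. Let $f\in C_0^\infty(B)$ be supported in $\{\psi>\eta(1-1/n)\}$, which is a neighbourhood of $x_0$. Let $\ell_f$ be the maximum of $\ell$ on $\supp f$, and let $\ell_{\min}$ be its minimum on $\{|x|\leq1\}$. Then
\begin{equation}\label{Scales}
\ell_f\lesssim e^{-\lambda\eta(1-1/n)},\qquad\ell_{\min}\gtrsim\lambda^{-1}e^{-\lambda\eta}.
\end{equation}

Take $U_0(x,y)=f(x)$. Then
$$ (D-Q)\widetilde U_0=(\ell(x)\ell(y))^{(n-2)/2}\big(\ell(x)^2L_1f(x),\ -\ell(y)^2q_2(y)f(x)\big). $$
On $N$ we have $\ell(x)\simeq\ell(y)$, and the fibres of $N$ have bounded volume. Since $dV_h=\ell^{-n}dV_g$ and $q_j\in L^p$, this form has norm $O(\ell_f^{(n-2)/2})$ in $\cY'$. Theorem \ref{Correct} gives $U\in\mathcal S_\lambda$ with
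\begin{equation}\label{Err}
\|\widetilde U-\widetilde U_0\|\lesssim\ell_f^{(n-2)/2}.
\end{equation}
On $S\times S$ we have $U_0=0$, $\ell\simeq1$ and $\varphi\lesssim1$. Therefore $I(U)\to0$, by Proposition \ref{Runge}.

It remains to compare $I(U)$ with $\int\chi qf$. Cover $\supp\chi q$ by balls $B_i$ of centre $x_i$ and radius $\ell_i=\ell(x_i)$, whose doubles have bounded overlap. There are $O(\ell_{\min}^{-n})$ of them. Let $A_i$ be the quadratic mean of $U-U_0$ over $2B_i\times2B_i$. By \eqref{Err},
$$ \sum_i\ell_i^{2(n-2)}A_i^2\lesssim\ell_f^{n-2}. $$

If $2B_i$ meets $\supp f$, let $\phi_j$ solve $L_j\phi_j=0$ in $2B_i$ with boundary value $1$. After rescaling to the unit ball, $\phi_j\to1$ in $H^1$, uniformly in $i$, because $\|q_j\|_{L^{n/2}(2B_i)}\to0$. Apply Lemma \ref{Trace}(ii) to $U-f(x_i)\phi_1(x)\phi_2(y)$ on these balls, and to $U$ on the others. In both cases
$$ \|U(y,y)-f\|_{L^{n/(n-2)}(B_i)}\lesssim\ell_i^{n-2}(A_i+o(1)), $$
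where $o(1)$ now refers to $\lambda\to\infty$.

Put $m_i=\|q\|_{L^{n/2}(B_i)}$. Then $\sum m_i^{n/2}\lesssim1$ and $\sum\ell_i^n\lesssim1$. By H\"older's inequality, $\sum m_i\ell_i^{n-2}\lesssim1$ and $(\sum m_i^2)^{1/2}\lesssim\ell_{\min}^{-(n-4)_+/2}$. Hence
$$ \Big|I(U)-\int\chi qf\Big|\lesssim\sum_im_i\ell_i^{n-2}(A_i+o(1))\lesssim\ell_{\min}^{-(n-4)_+/2}\,\ell_f^{(n-2)/2}+o(1). $$
By \eqref{Scales} this tends to zero, because $(n-2)(1-1/n)>(n-4)_+$.

We conclude that $\int\chi qf=0$ for all such $f$. Thus $q=0$ near $x_0$, which contradicts $x_0\in\partial\cO$. Hence $\cO$ is the whole interior of $\widehat M$, and $q_1=q_2$. This completes the proof of Theorem \ref{Main}.

\end{document}
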